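\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ws}{\mathcal{W}^s}
\newcommand{\Wu}{\mathcal{W}^u}
\newcommand{\tM}{\widetilde M}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

\title[Ergodicity and stable ergodicity of endomorphisms]{Ergodicity and Stable Ergodicity of Partially Hyperbolic Endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a volume-preserving, center bunched, essentially accessible partially hyperbolic endomorphism is ergodic, with no condition on its Jacobian. Center bunching can be dropped when the unstable manifolds through a point have enough different directions. It follows that, for every $r>1$ and every center dimension, stable ergodicity is $C^r$-dense among volume-preserving non-invertible partially hyperbolic endomorphisms.
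\end{abstract}

\maketitle

\section{Introduction}

Many proofs of ergodicity for smooth systems descend from an observation of Hopf \cite{Hop39}: time averages do not change along stable or unstable manifolds. Anosov \cite{Ano67} used it for uniformly hyperbolic systems, and Brin and Pesin \cite{BP74} took the first steps in the presence of a center direction. Following \cite{GPS94}, Pugh and Shub \cite{PS00} conjectured that stable ergodicity is $C^r$-dense among volume-preserving partially hyperbolic diffeomorphisms. They split this into two further conjectures: essential accessibility implies ergodicity, and stable accessibility is $C^r$-dense. Burns and Wilkinson \cite{BW10} proved the first for center bunched maps. All three hold when the center is one-dimensional \cite{RHRHU08}. For a general center, the two density statements are known in the $C^1$ topology \cite{DW03,ACW21} and remain open for $r\ge2$.

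The same questions can be asked of non-invertible maps. He \cite{He17} proved that accessibility is dense when the center is one-dimensional. Hammerlindl and Tyler \cite{HT25} extended the theorem of Burns and Wilkinson to $C^2$ center bunched endomorphisms with constant Jacobian. These two results settle the conjectures for endomorphisms that have both a one-dimensional center and a constant Jacobian. The latter is a real restriction, since preservation of volume only says that $\sum_{f(y)=x}|\det Df(y)|^{-1}=1$ for all $x$. Other criteria for ergodicity of conservative endomorphisms, based on a skew product structure or on Lyapunov exponents, appear in \cite{MU25,ACS25,And26}.

Here we remove the condition on the Jacobian, lower the regularity, and give two alternatives to center bunching. Each past orbit of a point $x\in M$ determines an unstable subspace of $T_xM$. Let $V^u(x)$ be the sum of all these subspaces, and let $V^{su}(x)=E^s(x)+V^u(x)$. The remaining terms are defined after the statements.

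\begin{theo}[Main]\label{main}
Let $f$ be a $C^{1+\alpha}$, volume-preserving, partially hyperbolic endomorphism, where $0<\alpha\le1$. Assume one of the following:
\begin{enumerate}[\upshape(a)]
\item $f$ is $\alpha$-center bunched;
\item $V^{su}(x)=T_xM$ for at least one $x\in M$;
\item $V^{su}(x)$ has codimension at most one for every $x\in M$.
\end{enumerate}
If $f$ is essentially accessible, then $f$ is ergodic, and its natural extension has the K-property.
\end{theo}

Case (a) with $\alpha=1$ contains the main theorem of \cite{HT25}. Case (c) always holds when the center is one-dimensional. Case (b) turns out to be typical. Call $f$ \emph{spanning} if $V^u(x)=T_xM$ for every $x\in M$.

\begin{theo}\label{dense}
Let $1<r\le\infty$ and let $\mu$ be a smooth volume on $M$. Among the $C^r$ partially hyperbolic endomorphisms of degree at least two, the spanning maps form a $C^1$-open and $C^r$-dense set. The same is true among those that preserve $\mu$.

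Every spanning $C^r$ map is accessible. If it is volume preserving, then it is ergodic and its natural extension has the K-property.
\end{theo}

So for non-invertible maps, the Pugh--Shub conjectures on the density of stable ergodicity and of stable accessibility both hold, with no condition on the center dimension, the bunching or the Jacobian. A theorem of Tsujii \cite{Tsu23} then gives more in the smooth case.

\begin{theo}\label{mixing}
Let $f$ be a spanning $C^\infty$ partially hyperbolic endomorphism preserving a smooth probability volume $\mu$. Then $f$ is exact. For every small $\tau>0$ there are $C>0$ and $\kappa<1$ such that
\[
\Big|\int \psi\cdot(\varphi\circ f^n)\,d\mu-\int\psi\,d\mu\int\varphi\,d\mu\Big|\le C\kappa^n\|\psi\|_{H^\tau}\|\varphi\|_{L^2}
\]
for all $n\geq0$, all $\psi$ in the Sobolev space $H^\tau(M)$ and all $\varphi\in L^2(\mu)$.
\end{theo}

We do not prove that essential accessibility implies ergodicity when (a), (b) and (c) all fail. That statement, even for non-invertible maps alone, would imply the open conjecture for diffeomorphisms. Indeed, the product of an essentially accessible diffeomorphism with a strongly expanding linear circle map is essentially accessible, and it is ergodic only if the diffeomorphism is.

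\bigskip

Let $M$ be a closed connected Riemannian manifold of dimension $d$. An \emph{endomorphism} is a local diffeomorphism $f\colon M\to M$. Its degree is the number of preimages of a point, and may equal one. We call $f$ \emph{volume preserving} if it preserves a probability measure $\mu$ whose density with respect to Riemannian volume is bounded away from $0$ and $\infty$. The \emph{space of orbits} $M_f$ consists of the sequences $\hat x=(x_n)_{n\in\Z}$ with $f(x_n)=x_{n+1}$. It carries the shift $\sigma$, the projection $\pi(\hat x)=x_0$, and a unique $\sigma$-invariant measure $\nu$ with $\pi_*\nu=\mu$. The system $(M_f,\sigma,\nu)$ is the natural extension.

As in \cite{HT25}, $f$ is \emph{partially hyperbolic} if there is a continuous invariant splitting
\[
T_{x_0}M=E^s(\hat x)\oplus E^c(\hat x)\oplus E^u(\hat x)
\]
over $M_f$ with the following property. For some Riemannian metric, there are continuous positive functions on $M_f$ with $\lambda^s,\lambda^u<1$ and $\lambda^s<\lambda^c<(\hat\lambda^c)^{-1}<(\lambda^u)^{-1}$ such that unit vectors $v^*\in E^*$ satisfy
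\[
\|Df\,v^s\|<\lambda^s,\qquad \lambda^c<\|Df\,v^c\|<(\hat\lambda^c)^{-1},\qquad (\lambda^u)^{-1}<\|Df\,v^u\|.
\]
We require $E^u\ne0$, but allow $E^s$ or $E^c$ to be zero. The dimensions of the bundles are regarded as fixed; they determine the splitting. The spaces $E^s$ and $E^{cs}=E^s\oplus E^c$ depend only on $x_0$. We say that $f$ is \emph{$\alpha$-center bunched} if the functions can be chosen with
\begin{equation}\label{bunch}
(\lambda^s)^\alpha<\lambda^c\hat\lambda^c\quad\text{and}\quad(\lambda^u)^\alpha<\lambda^c\hat\lambda^c.
\end{equation}
For $\alpha=1$ this is ordinary center bunching. For $C^{1+\alpha}$ diffeomorphisms, ergodicity under stronger bunching conditions is treated in \cite{BW10,Bro22}, and Saghin \cite{Sag25} studies holonomies under \eqref{bunch}. We claim no novelty for the conclusion of Theorem \ref{main} in degree one.

\subsection{Accessibility}
The stable manifolds form a foliation of $M$. The unstable leaves partition $M_f$, and their projections are the unstable manifolds in $M$, one for each past of a point \cite{Prz76}. A subset of $M$ is \emph{bisaturated} if it contains every stable or unstable manifold that it meets. The map is \emph{accessible} if $\emptyset$ and $M$ are the only bisaturated sets. It is \emph{essentially accessible} if every measurable bisaturated set has zero or full volume.

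\subsection{Proof outline}
Locally, $M_f$ is the product of a ball with a fiber of $\pi$. A constant Jacobian makes $\nu$ a product measure, and \cite{HT25} relies on this to apply Fubini's theorem and to extend juliennes in the fiber direction. In general $\nu$ is not a product. In Section \ref{sec:measures} we show instead that the sets produced by the Hopf argument are essentially saturated by the unstable foliation of \emph{every} sheet of $M_f$. After this step the fiber direction disappears from the problem.

Section \ref{sec:bunched} treats case (a). The strategy is that of \cite{GPS94,PS00,BW10}: compare balls with juliennes, and show that holonomy nearly preserves juliennes. Our juliennes are dynamical balls of varying radius, and a direct estimate on orbits takes the place of fake foliations.

Section \ref{sec:transverse} treats cases (b) and (c). Moving along several sheets in turn gives maps that are almost translations at small scales, and no bunching is needed to control them. Section \ref{sec:dense} proves Theorem \ref{dense} by perturbing along many different pasts independently.

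The use of transversality between unstable directions of different pasts, and of many-parameter perturbations to obtain it, goes back to Tsujii \cite{Tsu05}. Generic dependence of $E^u$ on the past is shown in \cite{He17,CM22}. For random diffeomorphisms, DeWitt, Dolgopyat and Zhang \cite{DDZ26} deduce ergodicity from stable directions in general position, by a multilinear Kakeya estimate. The K-property and Theorem \ref{mixing} are proved in the appendices.

\section{Sheets in the space of orbits}\label{sec:sheets}

From now on $f$ is $C^{1+\alpha}$ and partially hyperbolic. Constants $C$ may change from line to line, and $a\asymp b$ means $C^{-1}b\le a\le Cb$. We write $\vol$ for Lebesgue measure in a chart, and $\vol(A:D)=\vol(A\cap D)/\vol(D)$. A subset of $M$ and its preimage in the universal cover $\tM$ are denoted by the same letter.

A \emph{sheet} is a sequence $(F_n)_{n\in\Z}$ of lifts of $f$ to $\tM$. Each $F_n$ is a diffeomorphism, and these maps and their inverses are uniformly $C^{1+\alpha}$. A point $x=x_0\in\tM$ has an orbit $x_{n+1}=F_n(x_n)$, and we write $x_n=F^n(x)$. This orbit projects to an element of $M_f$, and every element of $M_f$ arises from some sheet. At each time $n$, the splitting and the rate functions therefore pull back to $\tM$.

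We need the classical theory of invariant foliations in the following form.

\begin{prop}\label{classical}
There is $\theta\in(0,\alpha]$ such that the following hold, with constants independent of the sheet.
\begin{enumerate}[\upshape(i)]
\item The bundles $E^s$ and $E^u$ are $\theta$-H\"older on $\tM$. They are tangent to invariant foliations $\Ws$ and $\Wu$ with uniformly $C^1$ leaves, which project to the stable and unstable manifolds of $f$. Local leaves depend continuously on the corresponding orbit in $M_f$.
\item The holonomy $h$ of $\Ws$ between smooth transversals $T$ and $T'$ is absolutely continuous, and its Jacobian at $y$ is
\[
\lim_{n\to\infty}\frac{\Jac(DF^n|_{T_yT})}{\Jac(DF^n|_{T_{h(y)}T'})}.
\]
The same holds for $\Wu$ with $n\to-\infty$.
\end{enumerate}
\end{prop}

See \cite{HPS77,BP74,PS72} and \cite[Chapters 3, 4 and 7]{Pes04}. The proofs use only uniform local estimates along orbits, so they apply to the sequence $(F_n)$. For the setting of endomorphisms, see \cite{Prz76,QXZ09} and \cite[Section 4]{HT25}.

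Fix a sheet, one of its two foliations, and a point $p$. Use $\exp_p$ as a chart. Let $E$ be the tangent bundle of the foliation, and let $Q\subset T_p\tM$ be the sum of the other two bundles at $p$. There is a uniform $\rho>0$ such that, for $\|x\|,\|v\|\le\rho$, the local leaf through $x$ meets $x+v+Q$ in exactly one point $H_v(x)$. We call $H_v$ a \emph{slide}. It is a homeomorphism onto its image, and $H_v\circ H_{v'}=H_{v+v'}$ where defined. Let $\ell_z(v)$ be the unique vector in $E(z)\cap(v+Q)$.

\begin{lemma}\label{slides}
For $\|x\|,\|z\|,\|v\|\le\rho$ and every Borel set $X\subset B(0,\rho)$,
\begin{gather}
\|H_v(x)-x-\ell_z(v)\|\le C\|v\|\,(\|x-z\|+\|v\|)^\theta,\label{almosttrans}\\
e^{-C\|v\|^\theta}\vol(X)\le\vol(H_vX)\le e^{C\|v\|^\theta}\vol(X).\label{jac}
\end{gather}
\end{lemma}

\begin{proof}
The path $t\mapsto H_{tv}(x)$ has velocity $\ell_{H_{tv}(x)}(v)$, so \eqref{almosttrans} follows from the H\"older continuity of $E$.

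The map $H_v$ sends each slice $a+Q$ to the slice $a+v+Q$ by holonomy. Suppose the foliation is $\Ws$; the other case is the same with time reversed. For some $\kappa<1$, the $j$-th iterates of $y$ and $H_v(y)$ are $O(\kappa^j\|v\|)$ apart. The distance between the iterated tangent planes of the two slices starts at $O(\|v\|)$. It is contracted exponentially by domination, and receives an error $O(\kappa^{\alpha j}\|v\|^\alpha)$ at step $j$. These distances therefore decay exponentially from size $O(\|v\|^\alpha)$. By Proposition \ref{classical}(ii), the holonomy has Jacobian $e^{O(\|v\|^\alpha)}$. Fubini's theorem gives \eqref{jac}.
\end{proof}

A Borel set $A\subset M$ is \emph{saturated in every sheet} if $\one_A\circ H_v=\one_A$ almost everywhere on $B(0,\rho)$ for every slide $H_v$. Here all sheets, both foliations and all points $p$ are allowed.

For small $b\in Q$, the \emph{plaque} $P_b$ consists of the points $H_v(b)$ with $v$ in a fixed small ball of $E(p)$. Let $m_{P_b}$ be its induced volume. The holonomy estimate above shows that $(v,b)\mapsto H_v(b)$ changes volume by a bounded factor. Hence
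\begin{equation}\label{disint}
\vol(X)\asymp\int m_{P_b}(X)\,db
\end{equation}
for Borel sets $X$ near $p$. If $A$ is saturated in every sheet, then the function $(v,b)\mapsto\one_A(H_v(b))$ is almost everywhere invariant under each translation in $v$. So almost every plaque lies, up to an $m_{P_b}$-null set, either in $A$ or in its complement.

\section{Measures in the space of orbits}\label{sec:measures}

In Sections \ref{sec:measures}--\ref{sec:transverse}, $f$ is volume preserving. A Borel set $A\subset M$ is \emph{bi-essentially saturated} if there are sets of full measure $X^s\subset M$ and $X^u\subset M_f$ such that
\begin{itemize}
\item $\one_A$ is constant on the intersection of $X^s$ with each stable leaf, and
\item $\one_A\circ\pi$ is constant on the intersection of $X^u$ with each unstable leaf.
\end{itemize}
The second condition concerns only $\nu$-typical pasts. The next result extends it to all pasts.

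\begin{prop}\label{everysheet}
A bi-essentially saturated set is saturated in every sheet.
\end{prop}

\begin{proof}
For stable slides this is immediate, because they preserve null sets.

For unstable slides, fix $p\in M$ and $v$. Let $B'=B(p,\rho)$, and let $B$ be an embedded ball whose interior contains the closures of all the local leaves used to define slides on $B'$. Put $\Sigma=\pi^{-1}(p)$. Each $\omega\in\Sigma$ determines an inverse branch of $f^n$ on $B$ for every $n$, and this identifies $\pi^{-1}(B)$ with $B\times\Sigma$. The space $Q=E^{cs}(p)$ does not depend on $\omega$. Let $H^\omega$ be the slide $H_v$ for the past $\omega$. The map
\[
\hat H(x,\omega)=(H^\omega x,\omega)
\]
is uniformly continuous on $B'\times\Sigma$ and moves points within their unstable leaves.

A cylinder $w\subset\Sigma$ of depth $n$ corresponds to one inverse branch $g_w$ of $f^n$. Let $J_w$ be the Jacobian of $g_w$. Since the density of $\mu$ is bounded above and below,
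\begin{equation}\label{cyl}
\nu(X\times w)=\mu(g_wX)\asymp\int_XJ_w\,d\!\vol.
\end{equation}
Backward orbits on an unstable leaf converge exponentially, and $\log|\det Df|$ is H\"older. Therefore
\begin{equation}\label{dist}
J_w(H^\omega x)\asymp J_w(x)\quad\text{for }\omega\in w.
\end{equation}
The constants in \eqref{cyl} and \eqref{dist} do not depend on $w$.

Define a measure $\nu_w$ on $B\times w$ by $d\nu_w=J_w(x)^{-1}d\nu$. By \eqref{cyl}, its projection to $B$ is uniformly comparable to volume. We claim that
\begin{equation}\label{quasi}
\hat H_*(\nu_w|_{B'\times w})\le C\nu_w
\end{equation}
with $C$ independent of $w$. Let $\Phi\ge0$ be continuous with compact support in $B\times w$. Split $w$ into cylinders $w'$ of depth $k$, and pick a point $\omega'$ in each $w'$. By uniform continuity, \eqref{cyl}, \eqref{dist} and \eqref{jac},
\begin{align*}
\int_{B'\times w}\Phi\circ\hat H\,d\nu_w
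&\le C\limsup_{k\to\infty}\sum_{w'}\int_{B'}\Phi(H^{\omega'}x,\omega')\,\frac{J_{w'}(x)}{J_w(x)}\,dx\\
&\le C\limsup_{k\to\infty}\sum_{w'}\int_{B}\Phi(y,\omega')\,\frac{J_{w'}(y)}{J_w(y)}\,dy
\ \le\ C\int\Phi\,d\nu_w.
\end{align*}
This proves \eqref{quasi}.

In particular, $\nu_w$-almost every point of $B'\times w$ lies in $X^u$ together with its image under $\hat H$. Hence $\one_A(H^\omega x)=\one_A(x)$ for $\nu_w$-almost every $(x,\omega)\in B'\times w$. For any continuous $\psi\colon M\to\R$, the triangle inequality and \eqref{quasi} give
\[
\int_{B'\times w}|\psi(H^\omega x)-\psi(x)|\,d\nu_w\le C\|\psi-\one_A\|_{L^1(B)}.
\]
Now let $w$ shrink to an arbitrary point $\omega_0\in\Sigma$. The integrand converges uniformly, and the projection of $\nu_w$ stays comparable to volume. Thus
\[
\int_{B'}|\psi\circ H^{\omega_0}-\psi|\,d\!\vol\le C\|\psi-\one_A\|_{L^1(B)}.
\]
Let $\psi\to\one_A$ in $L^1$. By \eqref{jac}, we obtain $\one_A\circ H^{\omega_0}=\one_A$ almost everywhere on $B'$.
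\end{proof}

\section{Proving the main theorem}\label{sec:main}

Call $A\subset M$ a \emph{Hopf set} if there are bi-essentially saturated sets $A_n$, $n\in\Z$, with $A_0=A$ and $A_n=f^{-1}(A_{n+1})$. In any sheet we then have $F_n(A_n)=A_{n+1}$. By Proposition \ref{everysheet}, each $A_n$ is saturated in every sheet. The following three lemmas are proved in Sections \ref{sec:bunched} and \ref{sec:transverse}.

\begin{lemma}\label{lemA}
If $f$ is $\alpha$-center bunched, then the Lebesgue density points of a Hopf set form a bisaturated set.
\end{lemma}

\begin{lemma}\label{lemB}
If $V^{su}(p)=T_pM$ and $A$ is a Hopf set, then $\one_A$ is almost everywhere constant on a neighborhood of $p$.
\end{lemma}

\begin{lemma}\label{lemC}
If $V^{su}$ has codimension exactly one at every point, then the Lebesgue density points of a Hopf set form a bisaturated set.
\end{lemma}

\begin{prop}\label{trivial}
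Under the hypotheses of Theorem \ref{main}, including essential accessibility, every Hopf set has measure zero or one.
\end{prop}

\begin{proof}
Let $A$ be a Hopf set. If (b) fails, then Lemma \ref{lemA} or Lemma \ref{lemC} applies. The set of density points of $A$ is then bisaturated and agrees with $A$ up to a null set, so essential accessibility gives the result.

Suppose that (b) holds. Let $O$ be the open set of points having a neighborhood that lies in $A$ up to a null set. By Lemma \ref{lemB}, we may assume $O\neq\emptyset$ after replacing $A$ by its complement. Slides are homeomorphisms that preserve null sets, and they preserve $A$ up to a null set. Hence $O$ is bisaturated. So $O$ has full measure, and then so does $A$.
\end{proof}

\begin{proof}[Proof of ergodicity in Theorem \ref{main}]
For a continuous function $\varphi\colon M\to\R$, let $\varphi^+\colon M\to\R$ and $\varphi^-\colon M_f\to\R$ be the upper limits of its forward and backward Birkhoff averages. The first is constant on stable leaves, the second is constant on unstable leaves, and $\varphi^-=\varphi^+\circ\pi$ holds $\nu$-almost everywhere. Thus each set $A=\{\varphi^+\le a\}$ is bi-essentially saturated. Since $f^{-1}A=A$, it is a Hopf set. By Proposition \ref{trivial}, $\varphi^+$ is almost everywhere constant.
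\end{proof}

We end this section with a reduction. Reversing time in a sheet, that is, passing to the sequence $(F_{-n-1}^{-1})$, exchanges $E^s$ with $E^u$, $\lambda^s$ with $\lambda^u$, and $\lambda^c$ with $\hat\lambda^c$. It preserves \eqref{bunch}, the statements of Section \ref{sec:sheets}, and the property of being saturated in every sheet. The proofs of Lemmas \ref{lemA} and \ref{lemC} are valid for the reversed sequence as well, and they allow the expanding bundle to be zero. Since leaves are connected, it is enough to prove the following statement for some uniform $\delta>0$.
\begin{quote}
$(*)$ In any sheet, if $x'$ lies on the local stable leaf of $x$ within distance $\delta$ and is a density point of $A$, then $x$ is a density point of $A$.
\end{quote}

\section{Saturation under center bunching}\label{sec:bunched}

We prove $(*)$ assuming \eqref{bunch}. Write the iterates $y_j$ of points near $x$ in the charts $\exp_{x_j}$. Then $x_j=0$ and $y_{j+1}=G_j(y_j)$, where the maps $G_j$ are uniformly $C^{1+\alpha}$. Put $L_j=DG_j(0)$. We use the splitting at $x_j$ and the uniformly equivalent norm
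\[
|w|=\max\{\|w^s\|,\|w^c\|,\|w^u\|\}.
\]
Balls in this section refer to this norm. Set $\beta=1/\hat\lambda^c$. For a rate function $\lambda$, write $\lambda_j=\lambda(x_0)\cdots\lambda(x_{j-1})$.

By compactness of $M_f$ there is $\kappa<1$ such that, with all rates evaluated at $x_j$,
\begin{gather*}
|L_j|_{E^s}|\le\kappa\lambda^s,\quad |L_j|_{E^{cs}}|\le\kappa\beta,\quad
|(L_j|_{E^{cu}})^{-1}|\le\kappa/\lambda^c,\quad |(L_j|_{E^u})^{-1}|\le\kappa/\beta,\\
\lambda^s\le\kappa\min\{1,\lambda^c\},\qquad(\lambda^s)^\alpha\beta\le\kappa\lambda^c.
\end{gather*}
Fix $\eps>0$, small in terms of $\kappa$ and the bounds on the rates. Choose $\delta<1/2$ so small that, on the ball of radius $10\delta$, we have $|DG_j-L_j|\le\eps$, and the stable and unstable plaques are graphs of slope at most $\eps$ over $E^s(x_j)$ and $E^u(x_j)$. We cut the plaques down to this size. If $|y_j|\le\delta$ for $0\le j\le n$, and $y'$ is on the stable plaque of $y$ with $|y'-y|\le\delta$, then
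\begin{equation}\label{contract}
|y_j'-y_j|\le\delta\lambda^s_j\quad\text{for }0\le j\le n.
\end{equation}

Let $x'$ be on the stable plaque of $x$ with $|x'|\le\delta$. Then $|x'_j|\le\delta\lambda^s_j$ for all $j\geq0$. Let $H=H_v$ be the stable slide with $v\in E^s(x)$ and $H(x)=x'$.

Put $r_n=\lambda^s_n/\lambda^c_n$. The number $r_n\beta_j$ is a product of $j$ factors $\lambda^s\beta/\lambda^c$ and $n-j$ factors $\lambda^s/\lambda^c$. Hence
\begin{equation}\label{small}
r_n\beta_j\le\kappa^n\quad\text{for }0\le j\le n.
\end{equation}
For $z\in\{x,x'\}$ and $K\ge1$, define the \emph{julienne}
\[
J_n(z,K)=\{y:\ |y_j-z_j|\le Kr_n\beta_j\text{ for }0\le j\le n\}.
\]
All statements below are for $n$ large.

\begin{lemma}\label{holonomy}
There is $K$, independent of $n$, such that $H(J_n(x,3))\subset J_n(x',K)$.
\end{lemma}

\begin{proof}
Let $y\in J_n(x,3)$ and $y'=H(y)$, and set $w_j=y'_j-y_j-x'_j$. By the definition of a slide, $w_0^s=0$ and $|y'-y|=|v|\le\delta$. By \eqref{contract},
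\[
|w_n|\le2\delta\lambda^s_n\le r_n\lambda^c_n.
\]
For $j<n$ we have
\[
w_{j+1}=\big[G_j(y_j+x_j'+w_j)-G_j(y_j+x'_j)\big]+\int_0^1\big(DG_j(x'_j+ty_j)-DG_j(ty_j)\big)y_j\,dt.
\]
The integral has norm at most $C|x_j'|^\alpha|y_j|\le C(\lambda^s_j)^\alpha r_n\beta_j\le Cr_n\lambda^c_j$. So
\[
w_{j+1}=L_jw_j+e_j,\qquad|e_j|\le\eps|w_j|+Cr_n\lambda^c_j.
\]

Let $W=\max_{0\le j\le n}|w_j|/\lambda^c_j$ and $C_0=\max(1/\lambda^c)$. Read the stable component of this equation forward and the center-unstable component backward. For $j<n$ this gives
\[
\max\Big\{\frac{|w^s_{j+1}|}{\lambda^c_{j+1}},\ \frac{|w^{cu}_j|}{\lambda^c_j}\Big\}\le\kappa W+\frac{|e_j|}{\lambda^c_{j+1}}\le(\kappa+C_0\eps)W+Cr_n.
\]
The only components not covered are $w_0^s$ and $w_n^{cu}$, which were bounded above. Since $\kappa+C_0\eps<1$, we conclude that $W\le Cr_n$. Finally, $\lambda^c<\beta$ gives
\[
|y'_j-x'_j|\le|y_j|+|w_j|\le(3+C)r_n\beta_j.\qedhere
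\]
\end{proof}

Fix this $K$. Let $u=\dim E^u$ and
\[
v_n=\frac{(r_n\beta_n)^u}{\Jac(DF^n|_{E^u(x)})}.
\]
If $u=0$, then unstable plaques are points with counting measure and $v_n=1$.

\begin{lemma}\label{plaques}
Every unstable plaque $P$ satisfies $m_P(J_n(x',K))\le Cv_n$. If $P$ meets $B(x,r_n)$, then $m_P(J_n(x,3))\ge C^{-1}v_n$.
\end{lemma}

\begin{proof}
A point $y$ in either julienne has $|y_j|\le C\kappa^j$ for $j\le n$, by \eqref{small}. Since $Df$ and $E^u$ are H\"older,
\begin{equation}\label{udist}
\Jac(DF^n|_{E^u(y)})\asymp\Jac(DF^n|_{E^u(x)}).
\end{equation}
Any two points of $P\cap J_n(x',K)$ stay within $2K\kappa^n$ of each other up to time $n$. By induction, their iterates remain on a common plaque. So $F^n(P\cap J_n(x',K))$ is a subset of one plaque and has diameter at most $2Kr_n\beta_n$. With \eqref{udist}, this gives the upper bound.

For the lower bound, define unstable plaques $P^0=P,P^1,\dots,P^n$ as follows. Let $p_j$ be the point of $P^j$ with $p_j^u=0$, and let $P^{j+1}$ be the plaque through $q=G_j(p_j)$. Then $|p_0|\le2r_n$. Moreover,
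\[
|p_{j+1}|\le|q^{cs}|+\eps|q^u|\le(\kappa\beta(x_j)+\eps+\eps^2)|p_j|\le\beta(x_j)|p_j|.
\]
Thus $|p_j|\le2r_n\beta_j$. Put $R_j=3r_n\beta_j$ and $D_j=\{z\in P^j:|z^u|\le R_j\}$. Every $z\in D_j$ satisfies $|z|\le R_j$.

We have $G_j(D_j)\subset P^{j+1}$. For $z\in D_j$, the vector $G_j(z)^u$ differs from $L_jz^u$ by at most $\eps R_j$. When $|z^u|=R_j$, we have $|L_jz^u|\ge\beta(x_j)R_j/\kappa$. A degree argument shows that $z^u\mapsto G_j(z)^u$ covers the ball of radius $(\beta(x_j)/\kappa-\eps)R_j\ge R_{j+1}$. Hence $G_j(D_j)\supset D_{j+1}$, and so
\[
F^{-n}(D_n)\subset P\cap J_n(x,3).
\]
The volume of $D_n$ is comparable to $(r_n\beta_n)^u$, and \eqref{udist} completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemA}]
Let $N$ be the complement of $A$. Call an unstable plaque \emph{bad} if almost all of it lies in $N$. Almost every other plaque meets $N$ in a null set. For $z\in\{x,x'\}$, let $\eta(z,r)$ be the measure of the set of $b$ for which $P_b$ is bad and meets $B(z,r)$. A plaque that meets $B(z,r)$ has volume at most $Cr^u$ in that ball, and at least $C^{-1}r^u$ in $B(z,2r)$. By \eqref{disint},
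\begin{equation}\label{balls}
C^{-1}\vol(N\cap B(z,r))\le r^u\eta(z,r)\le C\vol(N\cap B(z,2r)).
\end{equation}

The slide $H$ preserves $N$ up to a null set and satisfies \eqref{jac}. Lemmas \ref{holonomy} and \ref{plaques}, together with \eqref{disint}, give
\begin{align*}
v_n\,\eta(x,r_n)&\le C\vol(N\cap J_n(x,3))\\
&\le C\vol(N\cap J_n(x',K))\le Cv_n\,\eta(x',Kr_n).
\end{align*}
Combining this with \eqref{balls}, we get
\[
\vol(N\cap B(x,r_n))\le C\vol(N\cap B(x',2Kr_n)).
\]
If $x'$ is a density point of $A$, the right side is $o(r_n^d)$. Since $r_n\to0$ and $r_{n+1}/r_n$ is bounded below, $x$ is a density point of $A$. This proves $(*)$.
\end{proof}

\section{Saturation without center bunching}\label{sec:transverse}

Work in the chart $\exp_p$. Let $v_1,\dots,v_k\in T_pM$ be linearly independent unit vectors, each of which is stable, or unstable for some past of $p$. Each $v_i$ is tangent to a foliation of some sheet. For that foliation, put
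\[
H^i_t=H_{tv_i}\quad\text{and}\quad X_i(z)=\ell_z(v_i).
\]
The vector fields $X_i$ are H\"older and $X_i(0)=v_i$.

\begin{lemma}\label{translate}
Let $A$ be saturated in every sheet, let $L\ge1$, let $z$ be close to $0$, and let $0<t\le r$ be small. Suppose that $D\subset B(z,Lr)$ is a cube of side $t$, and that $e\in\operatorname{span}\{X_i(z)\}$ has $\|e\|\le Lr$. Then
\[
|\vol(A:D)-\vol(A:D+e)|\le Cr^{1+\theta}/t.
\]
The constants depend only on $f$, $L$ and a lower bound for $\|v_1\wedge\dots\wedge v_k\|$.
\end{lemma}

\begin{proof}
We may assume $r^{1+\theta}\le t$. Write $e=\sum t_iX_i(z)$ with $|t_i|\le Cr$, and set $\Phi=H^1_{t_1}\circ\dots\circ H^k_{t_k}$. By Lemma \ref{slides}, $\Phi(y)=y+e+O(r^{1+\theta})$ on $D$, and $\Phi$ changes volume by a factor $e^{O(r^\theta)}$. It preserves $A$ up to a null set. Therefore
\[
\vol(A\cap D)\le e^{Cr^\theta}\big(\vol(A\cap(D+e))+Cr^{1+\theta}t^{d-1}\big).
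\]
Divide by $t^d$, and then exchange the two cubes.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemB}]
Here we can take $k=d$, so every direction $e$ is allowed. Divide a small cube near $p$, of side $2r$, into $2^d$ cubes of side $r$. By Lemma \ref{translate}, the densities of $A$ in these cubes differ by $O(r^\theta)$. Their average is the density in the larger cube. So the density changes by $O(r^\theta)$ on passing from a cube to one of its dyadic children.

Let $D$ be a cube of side $r$ centered at $p$. Summing over generations and using the Lebesgue differentiation theorem, we get
\[
|\one_A-\vol(A:D)|\le Cr^\theta\quad\text{almost everywhere on }D.
\]
For small $r$ the right side is less than $1/2$, so $\one_A$ is almost everywhere constant on $D$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemC}]
At each $p$, choose $v_1,\dots,v_{d-1}$ as above spanning $V^{su}(p)$. The vectors $X_i(z)$ lie in $V^{su}(z)$, so they span it for $z$ near $p$. Thus $V^{su}$ is a H\"older hyperplane field, and by compactness Lemma \ref{translate} holds at all points with uniform constants. The field is invariant, because $Df$ maps $V^{su}(z)$ into $V^{su}(fz)$ and the dimensions agree.

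Let $\gamma(z)$ be the factor by which $Df$ scales the line $T_zM/V^{su}(z)$. Let $\gamma_n(z)$ be the product of these factors over $n$ steps. The function $\log\gamma$ is H\"older. Since the line is a quotient of $E^c$, we have $\gamma_n(x)\ge C^{-1}\lambda^c_n$, with the cocycle notation of Section \ref{sec:bunched}.

For each $z$, choose a cube in $T_z\tM$ centered at the origin, of side $2r$, with two faces parallel to $V^{su}(z)$. Let $\Delta_j(z,r)$ be the density in this cube of the complement of $A_j$. We claim that
\begin{equation}\label{step}
|\Delta_j(z,r)-\Delta_{j+1}(F_jz,\gamma(z)r)|\le Cr^{\theta/2}.
\end{equation}

To see this, first consider a parallelepiped centered at the origin of $T_z\tM$, with diameter and inradius comparable to $r$, and with two faces in the same two hyperplanes as the cube. Tile the slab between these hyperplanes by layers of cubes of side $t=r/\lceil r^{-\theta/2}\rceil$. By Lemma \ref{translate}, tiles in the same layer and within distance $O(r)$ of the origin have the same density up to $O(r^{\theta/2})$. The parallelepiped and the cube have the same proportion of their volume in each layer. Tiles meeting their boundaries account for a proportion $O(t/r)$. So the density of the complement of $A_j$ in the parallelepiped is $\Delta_j(z,r)+O(r^{\theta/2})$.

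Now $DF_j$ carries the cube at $z$ to such a parallelepiped at $F_jz$, with $r$ replaced by $\gamma(z)r$. Also $F_j(A_j)=A_{j+1}$. Replacing $DF_j$ by $F_j$ changes densities by $O(r^\alpha)$. This proves \eqref{step}.

Let $x$ and $x'$ be as in $(*)$. Then $d(x_j,x_j')\le C\lambda^s_j$ and $\gamma_j(x')\asymp\gamma_j(x)$. Given a small $r$, let $n$ be the first time at which $r\gamma_n(x)\ge\lambda^s_n$. It exists because $\lambda^c_n/\lambda^s_n\to\infty$. For $j\le n$,
\[
r\gamma_j(x)\le C\min\{\lambda^s_j,\ C^jr\}.
\]
Hence $\sum_{j\le n}(r\gamma_j(x))^{\theta/2}\to0$ as $r\to0$.

Since $d(x_n,x_n')\le Cr\gamma_n(x)$, there is a uniform $K$ such that the cube at $x_n$ of side $2r\gamma_n(x)$ lies in the cube at $x_n'$ of side $2Kr\gamma_n(x')$. The two cubes have comparable volumes. Applying \eqref{step} along both orbits gives
\begin{align*}
\Delta_0(x,r)&=\Delta_n(x_n,r\gamma_n(x))+o(1)\\
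&\le C\Delta_n(x'_n,Kr\gamma_n(x'))+o(1)=C\Delta_0(x',Kr)+o(1).
\end{align*}
This proves $(*)$.
\end{proof}

\section{Density of spanning endomorphisms}\label{sec:dense}

Let $f$ be a $C^r$ partially hyperbolic endomorphism, not necessarily volume preserving, and put $\alpha=\min\{r-1,1\}$. We use the standard consequences of the cone criterion; see \cite{HPS77,CM22}. There is a $C^1$-open neighborhood $\mathcal U$ of $f$, consisting of partially hyperbolic endomorphisms of the same degree, with these properties:
\begin{itemize}
\item $E^u_g(\hat x)$ is continuous in $(g,\hat x)$, and depends only on the derivatives $Dg(x_{-j})$ for $j\ge1$;
\item one H\"older exponent $\theta$ in Proposition \ref{classical}(i) works for all $C^{1+\alpha}$ maps $g\in\mathcal U$, and the H\"older constant is bounded in terms of the $C^{1+\alpha}$ norm of $g$.
\end{itemize}
We say that $g$ \emph{spans on} a set $B$ if $V^u_g(x)=T_xM$ for all $x\in B$.

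\begin{lemma}\label{open}
Spanning on a given compact set is a $C^1$-open condition. A spanning $C^r$ map is accessible.
\end{lemma}

\begin{proof}
If $V^u_f(p)=T_pM$, then finitely many pasts of $p$ suffice to span. For $g$ near $f$ and $p'$ near $p$, these pasts are approximated by $g$-pasts of $p'$, whose unstable spaces still span. Compactness gives the first claim.

For the second, choose a basis $v_1,\dots,v_d$ of unstable vectors at $p$, with slides $H^i_t$ as in Section \ref{sec:transverse}. By \eqref{almosttrans}, the continuous map $t\mapsto H^1_{t_1}\circ\dots\circ H^d_{t_d}(p)$ equals $\sum t_iv_i+o(\|t\|)$ in the chart. By a degree argument, its image contains a neighborhood of $p$. So every bisaturated set is open. The complement of a bisaturated set is bisaturated, and $M$ is connected.
\end{proof}

\begin{lemma}\label{local}
Suppose $\deg f\ge2$, and let $x\in M$. There are a closed ball $B$ centered at $x$ and a $C^1$-open neighborhood $\mathcal V\subset\mathcal U$ of $f$ with the following property. For every $C^r$ map $g\in\mathcal V$, there are $\mu$-preserving diffeomorphisms $h$, arbitrarily $C^\infty$-close to the identity, such that $h\circ g$ spans on $B$.
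\end{lemma}

\begin{proof}
If $d=1$, then $E^u=TM$ and there is nothing to prove. Assume $d\ge2$, and fix an integer $K>d/\theta+d-1$.

\medskip
\emph{The supports.} At most one preimage of $x$ is periodic, so $x$ has a non-periodic preimage $x^*$. For some large $n$, choose $K$ distinct points of $f^{-(n-2)}(x^*)$ and one preimage $y_i$ of each. Then $f^n(y_i)=x$, and the points $f(y_i)$ are distinct. Also $f^j(y_i)\ne y_k$ for all $i,k$ and $j\ge1$, since equality would give $f^j(x^*)=x^*$.

Choose small disjoint open balls $U_i$ around the $y_i$, in charts where $\mu$ is Lebesgue measure. Choose smaller closed balls $D_i\subset U_i$ around the $y_i$, and put $U=\bigcup U_i$. We can arrange the $U_i$, and then $B$ and $\mathcal V$, so that every $g\in\mathcal V$ satisfies:
\begin{enumerate}
\item $g$ is injective on $U$;
\item $g^j(U)\cap U=\emptyset$ for $1\le j\le n$;
\item $g^n(D_i)\supset B$ for each $i$.
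\end{enumerate}
We also take $B$ inside a single chart.

Fix a $C^r$ map $g\in\mathcal V$. By (1), every point has a preimage outside $U$. So every $z\in M$ has a $g$-past with $z_{-j}\notin U$ for all $j\ge1$. The pairs $(z,e)$, where $e$ is a unit unstable vector for such a past, form a compact set that projects onto $M$. We can therefore select such a vector $e(z)$ as a Borel function of $z$.

\medskip
\emph{The family.} Let $\Omega$ be a small compact neighborhood of the identity in $\mathrm{SL}(d,\R)\ltimes\R^d$, with Haar measure $dS\,db$. There is a smooth family of $\mu$-preserving diffeomorphisms $h_t$, indexed by $t=(S_i,b_i)_{i\le K}\in\Omega^K$ and compactly supported in $U$, such that $h_t(z)=S_iz+b_i$ on a neighborhood of $h_t^{-1}(D_i)$. The identity parameter gives the identity map. To construct it, write an affine divergence-free field $Y$ as $i_Y\mu=d\zeta$, with $\zeta$ linear in $Y$. Multiply $\zeta$ by a cutoff function and take the time-one map of the resulting field. Put $g_t=h_t\circ g$, and shrink $\Omega$ so that $g_t\in\mathcal U$.

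Fix $x'\in B$, and choose $y_i'\in D_i$ with $g^n(y'_i)=x'$. Let
\[
z=z(i,t)=h_t^{-1}(y'_i)=S_i^{-1}(y_i'-b_i),
\]
and let $(z_{-j})$ be the past associated with $e(z)$. By (2), the sequence
\[
\dots,\ z_{-2},\ z_{-1},\ y_i',\ g(y_i'),\ \dots,\ g^n(y'_i)=x'
\]
is a past of $x'$ for $g_t$. Moreover, $g_t=g$ near each of the points preceding $x'$ other than $z_{-1}$. Hence
\[
e_i(t)=Dg^n(y_i')\,S_i\,e(z)
\]
is an unstable vector for $g_t$ at $x'$. Its norm is bounded, and it depends only on $(S_i,b_i)$.

\medskip
\emph{The measure estimate.} Let $\xi$ be a unit covector at $x'$. The change of variables $(S_i,b_i)\mapsto(S_i,z)$ preserves the measure. For fixed $z$, we have $\xi(e_i)=\xi'(S_ie(z))$, where $\xi'=(Dg^n(y_i'))^*\xi$ has norm bounded above and below. Since $d\ge2$, the linear form $X\mapsto\xi'(Xe(z))$ on traceless matrices has norm bounded below. So, for small $\Omega$, the function $S\mapsto\xi'(Se(z))$ has gradient bounded below. By Fubini's theorem, the set of $(S_i,b_i)$ with $|\xi(e_i)|\le\eta$ has measure at most $C\eta$. Thus
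\begin{equation}\label{prob}
\operatorname{meas}\{t\in\Omega^K:\ |\xi(e_i(t))|\le\eta\text{ for all }i\}\le(C\eta)^K,
\end{equation}
uniformly in $x'$ and $\xi$.

Choose an $\eta^{1/\theta}$-net in $B$ and an $\eta$-net in the sphere of unit covectors. Together they give $O(\eta^{-d/\theta-(d-1)})$ pairs $(x',\xi)$. Suppose that $g_t$ does not span on $B$. Then some unit covector $\xi''$ annihilates $V^u_{g_t}(x'')$ for some $x''\in B$. Let $(x',\xi)$ be a nearest pair in the net.

For each $i$, take a sheet of $g_t$ containing the past of $x'$ constructed above. Its unstable space at $x''$ lies in $\ker\xi''$, and is within $C\eta$ of its unstable space at $x'$. The constant is uniform in $t$. Hence $|\xi(e_i(t))|\le C\eta$ for all $i$. By \eqref{prob}, the set of $t$ for which $g_t$ does not span on $B$ has outer measure at most
\[
C\eta^{K-d/\theta-(d-1)}.
\]
Letting $\eta\to0$ shows that this set is null. So there are parameters arbitrarily close to the identity for which $g_t$ spans on $B$.
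\end{proof}

\begin{proof}[Proof of Theorem \ref{dense}]
Openness and accessibility are given by Lemma \ref{open}. Ergodicity and the K-property then follow from Theorem \ref{main}(b).

For density, cover $M$ by finitely many balls $B_1,\dots,B_k$ from Lemma \ref{local}, and let $\mathcal V$ be the intersection of the corresponding neighborhoods. Perturb $f$ successively to make it span on $B_1,\dots,B_k$. Take each perturbation small enough to remain in $\mathcal V$ and, by Lemma \ref{open}, to keep spanning on the earlier balls. The result is $h\circ f$, where $h$ preserves $\mu$ and is as $C^\infty$-close to the identity as we wish. This map is $C^r$-close to $f$, and it preserves $\mu$ if $f$ does.
\end{proof}

\appendix

\section{K-property}\label{app:K}

We complete the proof of Theorem \ref{main}. As in \cite{BP74,BW10,HT25}, the point is that sets in the Pinsker algebra are essentially saturated. We use two facts from \cite[\S\S12--13]{Rok67}. First, the forward and backward tail algebras of a finite-valued stationary process both agree, modulo null sets, with its Pinsker algebra. Second, if an increasing sequence of factors generates an invertible system, and each factor has trivial Pinsker algebra, then the system has the K-property.

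Let $\mathcal P$ be the partition of $M$ generated by finitely many small geodesic balls. Let $\mathcal T^+$ and $\mathcal T^-$ be the forward and backward tail algebras, without completion, of the process $\hat x\mapsto(\mathcal P(x_n))_{n\in\Z}$. The $\eps$-neighborhood of $\partial\mathcal P$ has measure $O(\eps)$. By the Borel--Cantelli lemma, $\nu$-almost every $\hat x$ satisfies
\[
d(x_n,\partial\mathcal P)>n^{-2}\quad\text{for all large }|n|.
\]
For such an $\hat x$, all points of the stable leaf of $x_0$ eventually have the same forward itinerary. Likewise, all orbits in the unstable leaf of $\hat x$ eventually have the same backward itinerary.

An element of $\mathcal T^+$ has the form $\pi^{-1}(A)$, and membership in $A$ depends only on the eventual forward itinerary. This element agrees modulo $\nu$ with an element of $\mathcal T^-$. Hence $A$ is bi-essentially saturated. The shift permutes the elements of $\mathcal T^+$, so $A$ is a Hopf set. By Proposition \ref{trivial}, it has measure zero or one.

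Thus the factor generated by $\mathcal P$ has trivial Pinsker algebra. Take an increasing sequence of such partitions with diameters tending to zero. The corresponding factors generate $(M_f,\sigma,\nu)$, which therefore has the K-property. In particular, $f$ is mixing.

\section{Exponential mixing}\label{app:mixing}

Let $f$ be as in Theorem \ref{mixing}. Write $J(f^n)$ for the Jacobian of $f^n$ with respect to $\mu$, and let
\[
\mathcal L\psi(x)=\sum_{f(y)=x}\frac{\psi(y)}{J(f)(y)}
\]
be the transfer operator. For $t>0$, put
\[
B_t(n)=\sup_{x\in M}\ \sup_{\xi\in T_x^*M,\ \|\xi\|=1}\ \sum_{f^n(y)=x}\frac{\|(D_yf^n)^*\xi\|^{-t}}{J(f^n)(y)}.
\]
Tsujii's theorem \cite{Tsu23} states that if $f$ is a $C^\infty$ covering map and $\lim_nB_{2\tau}(n)^{1/n}<1$, then $\mathcal L$ is bounded on $H^\tau(M)$ and has essential spectral radius less than one. He calls such maps virtually expanding, and suggests that generic volume-expanding partially hyperbolic maps have this property. We verify it for spanning volume-preserving maps.

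\begin{lemma}
There is $\Lambda>1$ such that $B_t(n)\le C\Lambda^{-tn}$ for all small $t>0$ and all $n$.
\end{lemma}

\begin{proof}
Choose a past of $x$ at random, passing from a point to its preimage $y$ with probability $1/J(f)(y)$. These probabilities sum to one and are at least some $q>0$. Put $\xi_n=(D_{x_{-n}}f^n)^*\xi$. The sum defining $B_t(n)$ is then the expectation of $\|\xi_n\|^{-t}$.

Call a covector $\xi$ \emph{good} if $\|\xi|_{E^{cs}}\|<c\|\xi\|$. By uniform transversality, we can choose $c\in(0,1)$ so that a good covector satisfies $\|\xi|_{E^u}\|\ge c\|\xi\|$ for every past.

Since $f$ is spanning, each nonzero $\xi$ has a past on whose unstable space it does not vanish. By domination, $\xi_n$ is eventually good along that past. Goodness is an open condition. By compactness, there is $N$ such that every nonzero covector becomes good within $N$ steps along some past. So the first time $T$ at which $\xi_T$ is good satisfies
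\[
\mathbb P(T>kN)\le(1-q^N)^k.
\]

Let $\Lambda=\min(1/\lambda^u)>1$, and let $b\in(0,1)$ be a lower bound for the conorm of $Df$. If $n\ge T$, then restricting to $E^u$ gives $\|\xi_n\|\ge c\Lambda^{n-T}b^T$. If $n<T$, the same bound follows from $\|\xi_n\|\ge b^n$. Therefore
\[
\mathbb E\|\xi_n\|^{-t}\le c^{-t}\Lambda^{-tn}\,\mathbb E(\Lambda/b)^{tT}.
\]
For small $t$, the last expectation is bounded uniformly in $x$ and $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mixing}]
For small $\tau$, the lemma and Tsujii's theorem show that $\mathcal L$ has essential spectral radius less than one on $H^\tau$. By Theorem \ref{dense}, $f$ is mixing. So $\mathcal L^n\psi\to0$ weakly in $L^2$ whenever $\psi$ has mean zero. Hence $\mathcal L$ has no eigenvalue of modulus at least one on the invariant subspace of mean-zero functions in $H^\tau$. Its spectral radius on that subspace is therefore less than one. The stated estimate follows from $\int\psi\cdot(\varphi\circ f^n)\,d\mu=\int\mathcal L^n\psi\cdot\varphi\,d\mu$.

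Finally, suppose that $A=f^{-n}(A_n)$ for every $n$, with $A_n$ measurable. Apply the estimate with $\varphi=\one_{A_n}$ and let $n\to\infty$. This gives $\int_A\psi\,d\mu=\mu(A)\int\psi\,d\mu$ for every smooth $\psi$. So $\mu(A)\in\{0,1\}$, and $f$ is exact.
\end{proof}

\end{document}
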